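\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{Mixed Tate motives over $r$ places\\ and hyperlogarithms with $r$ poles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf An outline}. Goncharov's universality conjecture ([G], s.~1.7 and 7.3) predicts that every framed mixed Tate motive is a combination of the motivic versions of the hyperlogarithms
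\begin{equation}\label{hyp}
{\rm I}(a_0;a_1,\dots,a_n;a_{n+1})=\int_{a_0}^{a_{n+1}}\frac{dt}{t-a_1}\circ\dots\circ\frac{dt}{t-a_n}.
\end{equation}
For number fields it was recently proved by Kupers, Rudenko and Sierra [KRS]. Their theorem lets the number of distinct poles in (\ref{hyp}) grow with the weight $n$. For the ring $\Z$, on the other hand, the two poles $0$ and $1$ are enough in all weights, by Brown's theorem [B1].

We show that a bound independent of the weight exists for every ring of $S$-integers in every number field. When at least one prime is inverted we find its exact value: {\it the number of poles needed is the number of places removed}. In particular, for every prime $p$ the projective line minus three points, with its rational base points, generates all mixed Tate motives over $\Z[1/p]$.

This is deduced from a density theorem: the rational points of the moduli space $M_{0,r+2}$ are Zariski dense among the torsors under its motivic fundamental group which satisfy the evident local conditions. The proof combines Hodge theory with the circle method. It does not use [KRS].

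\medskip
{\bf 1. The number of poles}. Let $F$ be a number field, $\Sigma$ a finite set of its places containing the archimedean ones, and $\OO_\Sigma$ the ring of $\Sigma$-integers. Let ${\cal M}_T(\OO_\Sigma)\subset{\cal M}_T(F)$ be the categories of mixed Tate motives, and $\cA_\bullet(\OO_\Sigma)\subset\cA_\bullet(F)$ their Hopf algebras of framed objects ([G], ch.~3). For $a_i\in F$ the integral (\ref{hyp}) defines an element of $\cA_n(F)$. We say that it {\it has at most $r$ poles} if the set $\{a_1,\dots,a_n\}$ has at most $r$ elements.

\begin{theorem}\label{T1}
Suppose that $\Sigma$ contains a finite place, and let $r=|\Sigma|$.

a) Every element of $\cA_\bullet(\OO_\Sigma)$ is a polynomial over $\Q$ in motivic hyperlogarithms over $F$ with at most $r$ poles. Thus ${\cal M}_T(\OO_\Sigma)$ lies in the Tannakian category generated by the torsors of paths between $F$-points on the lines ${\mathbb A}^1-\{z_1,\dots,z_r\}$, $z_i\in F$.

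b) It does not lie in the Tannakian category generated by the torsors of paths on the lines ${\mathbb A}^1-\{z_1,\dots,z_{r-1}\}$.
\end{theorem}

If $\Sigma$ has no finite place then $|\Sigma|+1$ poles suffice, since we may add one. For $r=2$ there is only one curve, and no products are needed. Recall the multiple polylogarithms in one variable
$$
{\rm Li}_{n_1,\dots,n_m}(z):=\sum_{0<k_1<\dots<k_m}\frac{z^{k_m}}{k_1^{n_1}\cdots k_m^{n_m}} .
$$

\begin{theorem}\label{T2}
Let $F$ be $\Q$ or an imaginary quadratic field, $\p$ any prime of $F$, and $\Sigma=\{\infty,\p\}$. Then every element of $\cA_n(\OO_\Sigma)$, $n\ge1$, is a $\Q$-linear combination of the motivic multiple polylogarithms ${\rm Li}^{\cal M}_{n_1,\dots,n_m}(z)$, $z\in F-\{0,1\}$.
\end{theorem}

{\bf Example}. All periods of mixed Tate motives over $\Z[1/p]$ are polynomials in $(2\pi i)^{\pm1}$ and iterated integrals of $dt/t$, $dt/(t-1)$ between rational points. By Theorem \ref{T1}b), the projective line minus three points does not generate ${\cal M}_T(\Z[1/pq])$ for any two distinct primes $p,q$, whatever rational base points are allowed.

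\medskip
{\bf 2. The density theorem}. Fix $r\ge2$. Let $E$ be the set of pairs $\alpha=(i,j)$, $0\le i<j\le r$, and put $\ell_\alpha(z)=z_i-z_j$. Let ${\cal C}\subset{\mathbb A}^{r+1}$ be the complement of the hyperplanes $\ell_\alpha=0$. Its quotient by the affine group is $M_{0,r+2}$. Put $V=F^*\otimes\Q$, written additively. A point $z\in{\cal C}(F)$ gives a vector $[\ell(z)]\in V^E$.

Choose a base point $o\in M_{0,r+2}(F)$. For $r=2$ we normalize $(z_0,z_1,z_2)=(z,1,0)$, take for $o$ the unit tangent vector at $0$, and put $[\ell(o)]=0$. Let $\Pi$ be the motivic fundamental group at $o$ ([G], ch.~4; [DG], \S\S3--4). We view it through the canonical fiber functor. So it is a pro-unipotent group with an action of the motivic Galois group $U\rtimes{\mathbb G}_m$, where $U={\rm Spec}\,\cA_\bullet(F)$.

A $\Pi$-torsor in ${\cal M}_T(F)$ has a unique point fixed by ${\mathbb G}_m$. The action of $U$ on this point is given by a {\it cocycle}, that is, a ${\mathbb G}_m$-equivariant morphism
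$$
c:U\longrightarrow\Pi,\qquad c(gh)=c(g)\cdot g(c(h)).
$$
Let $c_z$ be the cocycle of the torsor of paths from $o$ to $z$. For $f\in\OO(\Pi)$ the element $f\circ c_z\in\cA_\bullet(F)$ is the motivic iterated integral of $f$ from $o$ to $z$. The weight one part of a cocycle is an element of $V^E/V$. Adding $[\ell(o)]$ to it we get the {\it Kummer class} $\kappa(c)$. Thus $\kappa(c_z)=[\ell(z)]$.

\begin{definition}
A vector $\kappa\in V^E$, or its class in $V^E/V$, is admissible if for every prime $\p$ there is a rooted binary tree with leaves $0,\dots,r$ such that $v_\p(\kappa_{ij})$ depends only on the vertex at which the paths from the root to $i$ and $j$ separate.
\end{definition}

The vectors $[\ell(z)]$ are admissible by the ultrametric inequality.

\begin{theorem}\label{T3}
Let $c$ be a cocycle with admissible Kummer class. Then for every $n$ there are finitely many $z_j\in M_{0,r+2}(F)$ and $m_j\in\Q$ such that
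$$
f\circ c=\sum_j m_j\,f\circ c_{z_j}\qquad\mbox{for all $f\in\OO(\Pi)$ of weight $\le n$}.
$$
\end{theorem}

Admissibility cannot be dropped. For example, the product of the valuations of $z$, $1-z$ and $z/(1-z)$ is always zero, and this is a linear condition on iterated integrals of weight three.

\medskip
{\bf 3. Earlier work}. Besides [B1], generation in all weights by one curve was proved by Deligne [D] and Hirose [Hi] for several families of cyclotomic rings. These theorems use finitely many base points with good reduction, and in this respect they say more than ours. In Theorem \ref{T1} the end points, and for $r\ge3$ the poles, run through infinite sets and have bad reduction outside $\Sigma$. The unwanted ramification cancels in the linear combinations.

The problem of exhausting $\cA_\bullet(\OO_\Sigma)$ by iterated integrals is central to the approach of Dan-Cohen and Wewers [DW] to the unit equation. Cocycles are the points of the motivic Selmer scheme, see [BKL], [Lu]. Admissibility is the analog for $M_{0,r+2}$ of the refined local conditions of Betts and Dogra [BeD].

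The analytic part is close in spirit to the counting of smooth solutions of $a+b=c$ in [LS], [Ha]. It uses standard tools: Vinogradov's bilinear estimate, the large sieve, and Heath-Brown's approximation by Ramanujan sums [HB]. The Hodge part uses the single valued periods of [BD], [B2].

\medskip
{\bf 4. The structure of the paper}. A linear relation satisfied by all $c_z$ is a polynomial identity between $[\ell(z)]$ and single valued hyperlogarithms of $z$. We test it on configurations in which every difference $z_i-z_j$ is a product of many primes. A polynomial in $[\ell(z)]$ is a sum of functions, each of which sees only a few of these primes. Any few of them turn out to be independent, except for a constraint on their sizes.

In chapter 2 we deal with the constraint on the sizes. In chapter 3 we prove the independence, and deduce that there are no unexpected identities. In chapter 4 we prove Theorem \ref{T3}, and in chapter 5 Theorems \ref{T1} and \ref{T2}.

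\section{Sums of functions of a few variables}

{\bf 1. The set up}. Let $d=[F:\Q]$, let $\varrho$ be the number of archimedean places, and $F_\infty=F\otimes\R$. For $w\in F_\infty^*$ put $x(w)=(\log|w|_v)_v\in\R^\varrho$, where $|\cdot|_v$ is the usual absolute value on $\R$ or $\C$. Give
$$
D:=\{w\in F_\infty^*\ |\ x(w)\in[-1,1]^\varrho\}
$$
the multiplicative Haar measure of mass one. Then $x(w)$ is uniform on the cube. Let $g_m$ be the density of a sum of $m$ independent copies of $x(w)$. It is positive on $(-m,m)^\varrho$, and Lipschitz if $m\ge2$.

Let $A=\coprod_{\alpha\in E}A_\alpha$ be a finite set. We call its elements {\it slots}, and write $\EE$ for the expectation on $D^A$. For $I\subset A$ define $\xi(w_I)\in(\R^\varrho)^E$ by
$$
\xi_\alpha(w_I)=\sum_{a\in I\cap A_\alpha}x(w_a).
$$

Let ${\cal F}_n\subset L^2(D^A)$ be the span of the functions which depend on at most $n$ slots. Each $f\in{\cal F}_n$ is an orthogonal sum $\sum_{|J|\le n}f_J$, where $f_J$ depends on $w_J$ and has mean zero in each slot of $J$ ([Ho]). Suppose that $|A_\alpha|\ge2n+2$. For $\lambda\in(\R^\varrho)^E$ put
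\begin{equation}\label{B}
K_I(\lambda;w_I)=\prod_\alpha g_{|A_\alpha-I|}\bigl(\lambda_\alpha-\xi_\alpha(w_I)\bigr),\qquad
B_\lambda(f,f')=\sum_{J,J'}\EE\bigl[f_J\overline{f'_{J'}}\,K_{J\cup J'}\bigr].
\end{equation}
The function $\lambda\mapsto B_\lambda(f,f')$ is the continuous density of the push forward of $f\overline{f'}\,dw$ by $\xi$. So $B_\lambda$ is a nonnegative Hermitian form on ${\cal F}_n$. It is bounded, and continuous in $\lambda$ for the operator norm.

\medskip
{\bf 2. A lower bound}. Let $\Omega$ be a compact space with a finite measure $dt$. Let $\lambda:\Omega\to(\R^\varrho)^E$ and $h_\beta:\Omega\to\C$ be continuous, with $\beta$ in a finite set. Assume that {\it the $h_\beta$ are linearly independent over the polynomials in $\lambda$}: if $\sum h_\beta\,p_\beta(\lambda)=0$ almost everywhere, then the polynomials $p_\beta$ are zero. For a tuple $f=(f_\beta)$ of elements of ${\cal F}_n$ put
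$$
\cQ(f)=\int_\Omega B_{\lambda(t)}\Bigl(\sum_\beta h_\beta(t)f_\beta,\ \sum_\beta h_\beta(t)f_\beta\Bigr)dt .
$$

\begin{proposition}\label{slice}
If $|A_\alpha|\ge\sup_t\|\lambda(t)\|_\infty+4n+2$ for all $\alpha$, then there is $c>0$ such that $\cQ(f)\ge c\|f\|^2$ for all $f$.
\end{proposition}

{\bf Proof}. We use induction on $n$. For $n=0$ the $f_\beta$ are constants, and the claim follows from $K_\emptyset(\lambda(t))>0$.

Let $n\ge1$. For $H\subset A$ with $|H|\le\max(n,2)$, let $\cQ_{w_H}$ be the form attached to the slots $A-H$ and the function $\lambda-\xi(w_H)$. By Fubini's theorem
\begin{equation}\label{fub}
\cQ(f)=\EE_{w_H}\,\cQ_{w_H}\bigl(f(w_H,\cdot)\bigr).
\end{equation}
If $n'<n$ and $|H|\le2(n-n')$, the induction assumption applies to $\cQ_{w_H}$ on ${\cal F}_{n'}$. By continuity and compactness its constant can be taken independent of $w_H$.

{\it The form $\cQ$ has no kernel}. Suppose that $\cQ(f)=0$, and take $H=\{a,b\}\subset A_\alpha$. By (\ref{fub}), $f(w_H,\cdot)$ is in the kernel of $\cQ_{w_H}$ for almost all $w_H$. Let $w_H,w'_H$ be two such points with $\xi(w_H)=\xi(w'_H)$. They define the same form, so $f(w_H,\cdot)-f(w'_H,\cdot)$ is in its kernel. This difference lies in ${\cal F}_{n-1}$, and hence is zero.

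So $f$ depends on $w_a,w_b$ only through $x(w_a)+x(w_b)$. Therefore $f$ is a function of the variables $x_a=x(w_a)$, and $\partial f/\partial x_a=\partial f/\partial x_b$ as distributions whenever $a,b$ lie in the same $A_\alpha$. Any derivative of order $n+1$ can then be taken in $n+1$ distinct slots, so it vanishes. It follows that the $f_\beta$ are polynomials in $\xi(w_A)$. Now $\cQ(f)=0$ means that $\sum h_\beta f_\beta(\lambda)=0$ almost everywhere. So $f=0$.

{\it The lower bound}. Suppose that there is a sequence of tuples $f$ with $\|f\|=1$ and $\cQ(f)\to0$. Every weak limit point is in the kernel of $\cQ$, so $f\to0$ weakly.

Cut $D$ into finitely many pieces on which $x$ varies by at most $\varepsilon$. Let $P_a$ be the averaging over these pieces in the slot $a$. There is an orthogonal decomposition
$$
f=\sum_{|H|\le n}f^H,\qquad f^H=\prod_{a\in H}(1-P_a)\prod_{a\notin H}P_a\ f .
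$$
The term $f^\emptyset$ lies in a fixed finite dimensional space, so $\|f^\emptyset\|\to0$. If $H\ne\emptyset$ then $f^H(w_H,\cdot)\in{\cal F}_{n-|H|}$. So (\ref{fub}) gives $\cQ(f^H)\ge c_0\|f^H\|^2$, with $c_0>0$ independent of $\varepsilon$.

Finally, let $a\in H-H'$. Then $P_a$ kills $f^H$ and fixes $f^{H'}$, and $P_aK_I=K_I+O(\varepsilon)$. So by (\ref{B}) the cross term $\cQ(f^H,f^{H'})$ is $O(\varepsilon)$. We get $\cQ(f)\ge c_0-O(\varepsilon)-o(1)$, which is absurd for small $\varepsilon$. The proposition is proved.

\section{Configurations with many prime factors}

Let $\OO$ be the ring of integers of $F$ and $\mathfrak d$ the different. Denote by $N$ the absolute value of the norm, and by $\phi$, $\mu$ the Euler and M\"obius functions on ideals. We normalize the measure $dt$ on $F_\infty$ so that $\OO$ has covolume one. Put $|t|=\max_v|t|_v$ and $e(t)=\exp(2\pi i\Tr t)$.

Fix $n$, and an even integer $k$ which is large in terms of $d$ and $n$. We take $|A_\alpha|=k$ for all $\alpha$. The parameter $y$ tends to infinity, and
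$$
X=y^k,\qquad L=\log y,\qquad\eta=\exp\bigl(-(\log L)^2\bigr).
$$
Implied constants may depend on all the data fixed before $y$. Notice that $\eta$ decays faster than every power of $L$, and more slowly than $\exp(-c\sqrt L)$ for every $c>0$.

\medskip
{\bf 1. Random primes}. Put $y_a=y\exp(c_a)$, where the $c_a$, $a\in A$, are distinct multiples of $3$ whose sum over each $A_\alpha$ is zero. Then $\prod_{a\in A_\alpha}y_a=X$, and prime elements in different regions $y_aD$ have different norms. Cut $D$ into $O(\eta^{-d})$ {\it cells}, which are products of intervals and annular sectors with sides $\asymp\eta$.

We use Mitsui's prime number theorem ([M]; see [K], Theorem 1.2.1). Fix $B$. Let $C\subset F_\infty$ be an open convex set in a ball $|t|\ll y$, let $N\mathfrak m\le L^B$, and let $b$ be a unit modulo $\mathfrak m$. Then the prime elements $\pi\in\OO$ satisfy
$$
\sum_{\pi\in C,\ \pi\equiv b\ (\mathfrak m)}\log N\pi=\frac{c_F\,{\rm vol}(C)}{\phi(\mathfrak m)}+O\bigl(y^d\exp(-c\sqrt L)\bigr),\qquad c_F,\,c>0 .
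$$
A narrow annular sector is a difference of two convex ones, so this applies to $y_aC$ for a cell $C$. On such a set $\log N\pi$ is constant up to $O(\eta)$. We get:

\smallskip
(M) {\it The set $y_aC$ contains $\asymp\eta^dy^d/L$ prime elements. If $N\mathfrak m\le L^B$, the mean of a nontrivial character of $(\OO/\mathfrak m)^*$ over them is $O(L^{-B'})$ for every $B'$.}
\smallskip

We also need some moduli which are much larger than $y$.

\begin{lemma}\label{del}
There is $\delta=\delta(d,n)>0$ such that, after deleting $O(y^{1/3})$ of the prime elements in the regions $y_aD$, the following holds. Let $q$ be a product of at most $2n$ remaining primes, let $1\le j\le L^B$ be an integer, and let $\chi$ be a character of $(\OO/jq^2)^*$ which is nontrivial on the factor $(\OO/q^2)^*$. If $y_aD$ contains no factor of $q$, then for every cell $C$ the mean of $\chi$ over the remaining primes of $y_aC$ is $O(y^{-\delta})$.
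\end{lemma}

{\bf Proof}. Put $Q=y^{4nd+1}$, $m=4(4nd+1)$ and $Z=y^m=Q^4$. There are $O(Q^2)$ primitive characters of groups $(\OO/\mathfrak f)^*$ with $N\mathfrak f\le Q$. We extend them by zero to $\OO$. For two different ones the function $\chi\overline{\chi'}$ has mean zero, and is periodic modulo a rational integer $\le Q^2$. So its sum over a cube in $\OO\cong\Z^d$ of side $\asymp Z$ is $O(Z^{d-1}Q^2)$. Hence the Gram matrix of these characters on the cube has norm $O(Z^d+Q^4Z^{d-1})=O(Z^d)$.

An element of $\OO$ is a product of $m$ primes of $y_aC$ in $O(1)$ ways. Therefore
$$
\sum_\chi\Bigl|\sum_{\pi\in y_aC}\chi(\pi)\Bigr|^{2m}\ll y^{2md}.
$$
Put $\delta=1/(16m)$. Call $\chi$ bad if one of the inner sums, for some $a$ and $C$, exceeds $y^{d-2\delta}$ in absolute value. There are $O(\eta^{-d}y^{1/4})$ bad characters. Delete all the primes which divide their conductors, $O(1)$ for each of them.

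The conductor of a character as in the statement is divisible by a remaining prime. So the primitive character inducing it is not bad, and the estimate follows from (M). The lemma is proved.

\medskip
The deletion does not affect (M). For each slot $a$, cut each cell $C$ into parts of equal measure, one for each remaining prime of $y_aC$. This defines a random prime $\pi_a=\pi_a(w_a)$ with $|\pi_a/y_a-w_a|\ll\eta$. It takes each value with probability $O(Ly^{-d})$.

A vector $s\in(\OO-0)^E$ is {\it locally soluble} if for every prime $\p$ there is $z\in\OO_\p^{r+1}$ with $v_\p(\ell_\alpha(z))=v_\p(s_\alpha)$ for all $\alpha$. For $z\in\OO^{r+1}$ let ${\cal E}_s(z)$ be the event
$$
\ell_\alpha(z)=s_\alpha\prod_{a\in A_\alpha}\pi_a\qquad\mbox{for all }\alpha\in E .
$$

\begin{theorem}\label{count}
Let $s$ be locally soluble, and put $\lambda_\alpha(t)=x(\ell_\alpha(t)/s_\alpha)$. There is $\mathfrak S>0$ such that for every smooth compactly supported function $\Phi$ on ${\cal C}(F_\infty)$ and every $I\subset A$ with $|I|\le2n$, uniformly in $w_I$,
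$$
\sum_{z\in\OO^{r+1}}\Phi(z/X)\,{\bf P}\bigl({\cal E}_s(z)\,|\,w_I\bigr)=
X^{d(r+1-|E|)}\Bigl(\mathfrak S\int\frac{\Phi(t)\,K_I(\lambda(t);w_I)}{\prod_\alpha N\ell_\alpha(t)}\,dt+o(1)\Bigr).
$$
\end{theorem}

We prove it in the next two subsections. Fix $w_I$ and put
$$
q_\alpha=\prod_{a\in I\cap A_\alpha}\pi_a,\qquad q=\prod_\alpha q_\alpha,\qquad q'_\alpha=q/q_\alpha .
$$
The archimedean absolute values of each of these elements are comparable to each other, and are $O(y^{2n})$.

\medskip
{\bf 2. The Fourier transform of a product of primes}. Fix $\alpha$ and write $q'=q'_\alpha$. Put $Y=\prod_{a\in A_\alpha-I}y_a$. Let $\nu(u)$ be the probability that $\prod_{a\in A_\alpha-I}\pi_a=u$. By unique factorization of ideals, $\nu\ll L^kY^{-d}$. The product of the corresponding $w_a$ has the Lipschitz density
\begin{equation}\label{rho}
\rho(t)=c'_F\,g_{|A_\alpha-I|}(x(t))/Nt
\end{equation}
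with respect to $dt$, where $c'_F>0$ depends only on $F$.

Let $c_\rr$ be the sum of the additive characters of $\OO$ of conductor $\rr$. For squarefree $\rr$ one has $c_\rr(u)=\prod_{\p|\rr}(N\p\cdot1_{\p|u}-1)$. For $R=L^B$ put
$$
\Lambda_R(u)=\sum_{N\rr\le R}\frac{\mu(\rr)}{\phi(\rr)}c_\rr(u),\qquad
\nu_R(u)=Y^{-d}\rho(u/Y)\,\Lambda_R(u)\,1_{(u,q')=1}.
$$
Then $\nu_R\ll RY^{-d}$.

\begin{lemma}\label{four}
Uniformly in $b\in\OO/q'$ and $\theta\in F_\infty$,
$$
\sum_{u\equiv b\ (q')}\bigl(\nu(u)-\nu_R(u)\bigr)e(\theta u)\ \ll\ \frac{L^{k+1}R^{-1/(2d)}}{Nq'} .
$$
\end{lemma}

{\bf Proof}. We may assume that $b$ is a unit. Notice that $\phi(q')=(1+O(y^{-d}))Nq'$. Call $\theta$ {\it major} if
$$
\theta=\frac a{jq'^2}+\beta,\qquad a\in\mathfrak d^{-1},\quad j\in\Z,\quad1\le j\le R^2,\quad|\beta|\le R^2/Y .
$$

i) {\it Let $\theta$ be major}. Write $e(au/jq'^2)=\psi_1(u)\psi_2(u)$, where $\psi_1,\psi_2$ are additive characters modulo $j$ and $q'^2$. Let $\rr$ be the conductor of $\psi_1$, and put
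$$
M=\frac1{Nq'}\cdot\bigl(\mbox{the mean of $\psi_2$ on $b+q'\OO$}\bigr)\cdot\int\rho(t)e(\beta Yt)\,dt .
$$
Condition on the cells containing the $w_a$, $a\in A_\alpha-I$. Then the $\pi_a$ are independent and uniform on their sets, and $e(\beta u)$ is constant up to $O(R^2\eta)$. Expand the law of $u$ modulo $jq'^2$ in multiplicative characters. The nontrivial characters modulo $j$ are controlled by (M). Each of the other nontrivial ones has mean $O(y^{-\delta(k-2n)})$ by Lemma \ref{del}, and there are at most $y^{4nd+1}$ of them. Since $k$ is large, $u$ lies in each unit class with probability $(1+O(R^{-1}))/\phi(jq'^2)$.

The mean of $\psi_1$ on the units is $\mu(\rr)/\phi(\rr)$. So the sum for $\nu$ is $M\mu(\rr)/\phi(\rr)$, up to $O(R^{-1}/Nq')$.

For $\nu_R$, take one term of $\Lambda_R$ at a time, and replace the sum over each residue class by an integral. The relative error is $y^{O(nd)}/Y$. We get $M$ times the mean of $\psi_1\Lambda_R$. This mean is $\mu(\rr)/\phi(\rr)$ if $N\rr\le R$, and zero otherwise. In the second case $1/\phi(\rr)\ll R^{-1/2}$. So the estimate holds.

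ii) {\it Let $\theta$ be not major}. We bound the two sums separately. The function $\Lambda_R$ is a combination of characters $e(\gamma u)$, $\gamma\in(N\rr)^{-1}\mathfrak d^{-1}$, whose coefficients have total size $O(R)$. For each of them the distance from $(\theta+\gamma)q'$ to $\mathfrak d^{-1}$ is $\gg R^2|q'|/Y$. Write $u=b+q'h$ and sum by parts in a suitable coordinate of $h$. Since $\rho$ is Lipschitz, each character contributes $O(R^{-2}/Nq')$. So the sum for $\nu_R$ is $O(R^{-1}/Nq')$.

For $\nu$, divide the slots of $A_\alpha-I$ into two nearly equal groups. Accordingly $u=u_1u_2$ and $Y=Y_1Y_2$. Fix one of the $\phi(q')$ pairs of classes with $b_1b_2\equiv b$, and write $u_i=b_i+q'h_i$. The corresponding part of the sum is
\begin{equation}\label{bil}
L^kY^{-d}\sum_{h_1,h_2}a_1(h_1)a_2(h_2)\,e(\theta q'^2h_1h_2),\qquad a_i\ll1,
\end{equation}
where $h_i$ runs over a cube of side $N_i\asymp Y_i/|q'|$.

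Recall Vinogradov's estimate ([IK], ch.~13). If $|\vartheta-a/j|\le j^{-2}$ with $(a,j)=1$ and $j\le N_1N_2$, then a bilinear form in $\exp(2\pi i\vartheta m_1m_2)$, $|m_i|\le N_i$, with bounded coefficients is
$$
\ll N_1N_2\Bigl(\frac1j+\frac1{N_1}+\frac1{N_2}+\frac j{N_1N_2}\Bigr)^{1/2}\log(N_1N_2).
$$
Apply Dirichlet's theorem with the bound $j\le N_1N_2R^{-1/d}$. We see that either such a form is $O(N_1N_2LR^{-1/(2d)})$, or there is $j\le R^{1/d}$ with $\|j\vartheta\|\ll R^{1/d}/(N_1N_2)$.

Let $\omega_1=1,\omega_2,\dots,\omega_d$ be the basis of $\OO$ used for the coordinates, and $\vartheta_i=\Tr(\theta q'^2\omega_i)$. Suppose that the second alternative holds for all $\vartheta_i$. Multiplying the denominators we get $j\le R$ such that $j\theta q'^2$ is within $O(R|q'|^2/Y)$ of $\mathfrak d^{-1}$. Then $\theta$ is major. So the first alternative holds for some $i$. In (\ref{bil}) freeze all coordinates except the $i$-th of $h_1$ and the first of $h_2$. We find that (\ref{bil}) is $O(L^{k+1}R^{-1/(2d)}(Nq')^{-2})$. It remains to sum over $(b_1,b_2)$. The lemma is proved.

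\medskip
{\bf 3. Proof of Theorem \ref{count}}. We restore the index $\alpha$, and extend $\nu_\alpha,\nu_{\alpha,R}$ by zero outside $\OO$. The sum to be computed is
\begin{equation}\label{sum}
\sum_z\Phi(z/X)\prod_\alpha\nu_\alpha\Bigl(\frac{\ell_\alpha(z)}{s_\alpha q_\alpha}\Bigr).
\end{equation}
Number the elements of $E$. We replace $\nu_\alpha$ by $\nu_{\alpha,R_\alpha}$ for $\alpha=1,2,\dots$ in turn, where the $R_\alpha$ are powers of $L$.

Consider the step which concerns $\alpha=(i,j)$. Expand $\Phi$ in an absolutely convergent Fourier series on a box containing its support. So we may assume that it is a product of bounded functions of the separate points $z_0,\dots,z_r$. Fix $z$ modulo $q$. At most $(Nq)^r$ classes contribute, since each prime factor of $q$ imposes one congruence. In a given class each point takes $O(H)$ values, where $H=X^d/Nq$.

Now freeze all the points except $z_i,z_j$. Only one factor depends on both of them, and by Parseval's identity
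$$
\Bigl|\sum_{z_i,z_j}a(z_i)b(z_j)h(z_i-z_j)\Bigr|\le\|a\|_2\,\|b\|_2\,\sup|\widehat h| .
$$
Lemma \ref{four} bounds $\widehat h$. Each other factor $\alpha'$ is at most $X^{-d}Nq_{\alpha'}$ times $O(L^k)$ or $O(R_{\alpha'})$. Since $1/Nq'_\alpha=H\cdot X^{-d}Nq_\alpha$, the error in this step is
$$
\ll(Nq)^r\cdot H^{r+1}\cdot X^{-d|E|}Nq\cdot L^{k|E|+1}R_1\cdots R_{\alpha-1}R_\alpha^{-1/(2d)} .
$$
If each $R_\alpha$ is a large enough power of $L$ compared with the previous ones, this is $o(X^{d(r+1-|E|)})$.

By (\ref{rho}), after all the replacements the summand in (\ref{sum}) is $(c'_FX^{-d})^{|E|}$ times the product of three factors. With $t=z/X$, they are
$$
\frac{\Phi(t)\,K_I\bigl(\lambda(t);(\pi_a/y_a)_{a\in I}\bigr)}{\prod_\alpha N\ell_\alpha(t)},\qquad
\prod_\alpha Ns_\alpha\,1_{s_\alpha|\ell_\alpha(z)}\,\Lambda_{R_\alpha}\Bigl(\frac{\ell_\alpha(z)}{s_\alpha}\Bigr),\qquad
Nq\prod_\alpha1_{(\ell_\alpha(z),q)=(q_\alpha)} .
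$$
The first is Lipschitz in $t$. Expand the second as a sum over the tuples $(\rr_\alpha)$. Each term of it, and the third factor, are periodic with coprime periods. Their sizes and periods are $y^{O(nd)}$, and $k$ is large. So we may replace these two factors by their means, and the sum by an integral. The mean of the third factor is $1+O(y^{-d})$. Replacing $\pi_a/y_a$ by $w_a$ in the first costs $O(\eta)$.

The mean of the term $(\rr_\alpha)$ is a product of local means. Suppose that $\p\nmid\prod s_\alpha$. If $\p$ divides exactly one $\rr_\alpha$, the local mean is zero. If it divides at least two, the local mean is at most $4/N\p^2$ in absolute value. Indeed, $|c_\p|/\phi(\p)$ is bounded by $1$ and has mean $2/N\p$, and two distinct forms $\ell_\alpha$ are independent modulo $\p$. So the sum over all tuples converges absolutely, and the mean of the second factor tends to
$$
\prod_\p\Bigl(1-\frac1{N\p}\Bigr)^{-|E|}N\p^{\sum_\alpha v_\p(s_\alpha)}\cdot
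{\rm vol}\bigl\{z\in\OO_\p^{r+1}\ |\ v_\p(\ell_\alpha(z))=v_\p(s_\alpha)\mbox{ for all }\alpha\bigr\}.
$$
The factors of this product are $1+O(N\p^{-2})$, and they are positive by local solubility. The theorem is proved.

\medskip
{\bf 4. Polynomial identities}. By a polynomial on $V^E$ we mean a finite sum of restrictions to the diagonal of $\Q$-multilinear maps $(V^E)^j\to\C$. No continuity or finiteness of support is required.

\begin{theorem}\label{ident}
Let $\Omega\subset{\cal C}(F_\infty)$ be a nonempty connected open set, stable under multiplication by $\R_{>0}$. Let $h_\beta$ be finitely many $\R_{>0}$-invariant real analytic functions on $\Omega$, linearly independent over the polynomials in the functions $\log|\ell_\alpha|_v$. Let $P_\beta$ be polynomials on $V^E$ such that
\begin{equation}\label{id}
\sum_\beta h_\beta(z)\,P_\beta([\ell(z)])=0\qquad\mbox{for all }z\in\Omega\cap F^{r+1}.
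\end{equation}
Then every $P_\beta$ vanishes on all admissible vectors.
\end{theorem}

{\bf Proof}. Let $n$ be the maximal degree of the $P_\beta$. It is enough to show that their homogeneous parts of degree $n$ vanish on the admissible vectors. Indeed, $[\ell(z)]$ is admissible, so we can then remove these parts from (\ref{id}) and use induction on $n$.

Take a finite set $S$ of primes, containing those of norm $\le r$, and a rooted binary tree $T_\p$ for each $\p\in S$. Let $W\subset V^E$ be the finite dimensional space of the vectors whose valuations vanish outside $S$ and are compatible with $T_\p$ for $\p\in S$. Every admissible vector lies in such a space.

Let $\varpi_\p$ generate a positive power of $\p$. Let $m_\p$ be a nonnegative integer valued function on the inner vertices of $T_\p$, strictly increasing away from the root. Denote by $m_\p(i,j)$ its value at the vertex where the paths to $i$ and $j$ separate. Put
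$$
s_\alpha=\varepsilon_\alpha\prod_{\p\in S}\varpi_\p^{m_\p(\alpha)},\qquad\varepsilon_\alpha\in\OO^* .
$$
This vector is locally soluble. For $\p\notin S$, take the $z_i$ distinct modulo $\p$. For $\p\in S$, let $z_i$ be the sum of $\varpi_\p^{m_\p}$ over the vertices at which the path to $i$ turns right. The classes $[s]$ are Zariski dense in $W$. Choose a finite set of such $s$ on which no nonzero polynomial of degree $\le n$ on $W$ vanishes.

Choose a nonzero smooth $\psi\ge0$ with compact support in $\Omega$. Take $k$ so large that, for each chosen $s$, both Theorem \ref{count} and Proposition \ref{slice} apply. In the latter we use the measure $\psi\,dt/\prod N\ell_\alpha$ on the support of $\psi$, and $\lambda_\alpha=x(\ell_\alpha/s_\alpha)$. Put
$$
u(w)=\Bigl(\sum_{a\in A_\alpha}[\pi_a]\Bigr)_\alpha\in V^E,\qquad f_\beta(w)=P_\beta\bigl([s]+u(w)\bigr).
$$
By multilinearity $f_\beta\in{\cal F}_n$. By (\ref{id}),
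$$
\sum_{z\in\OO^{r+1}}\psi(z/X)\ \EE\Bigl[\,\Bigl|\sum_\beta h_\beta(z/X)f_\beta\Bigr|^2\,1_{{\cal E}_s(z)}\Bigr]=0 .
$$
Expand $f_\beta=\sum_Jf_{\beta,J}$. Apply Theorem \ref{count} to each term $f_{\beta,J}\overline{f_{\beta',J'}}$, with $I=J\cup J'$ and $\Phi=\psi h_\beta\overline{h_{\beta'}}$. The number of terms is bounded, and the error is uniform in $w_I$. So
$$
\mathfrak S\,\cQ(f)+o(\|f\|^2)=0 .
$$
The constant in Proposition \ref{slice} does not depend on $y$. Hence $f=0$ for large $y$.

The random primes do not depend on $s$. So there is one vector $u\in V^E$ such that $P_\beta([s]+u)=0$ for all $\beta$ and all chosen $s$. Then $\kappa\mapsto P_\beta(\kappa+u)$ is zero on $W$. Its part of degree $n$ is the same as that of $P_\beta$. The theorem is proved.

\section{The motivic torsors of paths on $M_{0,r+2}$}

{\bf 1. Cocycles and words}. Let $\uu$ and $\g$ be the graded Lie algebras of $U$ and $\Pi$. We index their components by positive weights, so $\uu_1=V^\vee$. The Lie algebra $\g$ is generated by elements $t_\alpha$, $\alpha\in E$, of weight one. They satisfy the infinitesimal braid relations and $\sum t_\alpha=0$. An element $u\in\uu$ acts on $\g$, and on its enveloping algebra, by a derivation $\partial_u$.

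A cocycle $c$ is the same as a homomorphic section $\rho_c$ of the projection
$$
\Pi\rtimes(U\rtimes{\mathbb G}_m)\longrightarrow U\rtimes{\mathbb G}_m
$$
which is the identity on ${\mathbb G}_m$. Its differential is $u\mapsto\gamma(u)+u$, with $\gamma:\uu\to\g$. The semidirect product acts on $\Pi$, and $c(g)=\rho_c(g)\cdot1$. So for $u_i\in\uu$
\begin{equation}\label{word}
\langle u_1\cdots u_j,\ f\circ c\rangle=\bigl\langle f,\ (\partial_{u_1}+\gamma(u_1))\cdots(\partial_{u_j}+\gamma(u_j))\cdot1\bigr\rangle ,
\end{equation}
where $\gamma(u)$ acts by left multiplication.

\medskip
{\bf 2. The Hodge generators}. Choose an embedding $F\hookrightarrow\C$ for each archimedean place $v$. Let $M$ be a mixed Tate motive and $\omega(M)$ its canonical fiber. The Hodge realization at $v$ identifies $\omega(M)\otimes\C$ with the complexified Betti space. So this space has two real structures. The product of the Betti conjugation and the conjugation with respect to $\omega(M)\otimes\R$ is a linear tensor automorphism. Thus it is a complex point of $U\rtimes{\mathbb G}_m$. Write it as
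$$
\Fr_v=\exp\Bigl(\sum_{m\ge1}\sigma_{v,m}\Bigr)\cdot\iota,\qquad\iota=-1\in{\mathbb G}_m ,
$$
where $\sigma_{v,m}$ has weight $m$. If $v$ is real then $\Fr_v$ is the Frobenius at infinity. It is an involution, so $\sigma_{v,m}=0$ for even $m$. From now on we exclude these pairs $(v,m)$.

On an extension of $\Q(0)$ by $\Q(m)$ with period $p$ the functional $\sigma_{v,m}$ takes the value $p-(-1)^m\overline p$. This is a nonzero multiple of the Beilinson regulator. So by [Bo], [Be] (see [G], s.~3.4), for each $m\ge2$ the $\sigma_{v,m}$ restrict to a basis of the dual of $K_{2m-1}(F)\otimes\C$. Therefore {\it the weight one component and the $\sigma_{v,m}$, $m\ge2$, generate the complexified motivic Lie algebra}.

Denote by $\gamma_z$ and $\rho_z$ the maps attached to $c_z$.

\begin{proposition}\label{hodge}
For every $n$ there are an open set $\Omega$ as in Theorem \ref{ident} and $\R_{>0}$-invariant real analytic functions $p_{v,m}:\Omega\to\g_m\otimes\C$, $2\le m\le n$, such that:

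a) $p_{v,m}(z)=\gamma_z(\sigma_{v,m})$ for $z\in\Omega\cap F^{r+1}$.

b) The coordinates of the $p_{v,m}$ and the functions $\log|\ell_\alpha|_v$ are algebraically independent.
\end{proposition}

{\bf Proof}. We work modulo weights $>n$. Fix $z_*\in M_{0,r+2}(F)$ and a small ball around it in each $M_{0,r+2}(F_v)$. Let $\Omega$ be a component of the preimage of the product of these balls. Let $H_v(z)\in\Pi(\C)$ be the ordered exponential of $\sum t_\alpha\,d\log\ell_\alpha$ from $z_*$ to $z$ inside the $v$-th ball.

Let $G\in\Pi(\C)$ be the image of a Betti path from $o$ to a rational point $z$. It is fixed by the Betti conjugation, so $\rho_z(\Fr_v)\cdot\overline G=G$. This means that $\rho_z(\Fr_v)=G\,\Fr_v\,\overline G^{\,-1}$. Composing paths we get
\begin{equation}\label{sv}
\rho_z(\Fr_v)=H_v(z)\,\rho_{z_*}(\Fr_v)\,\overline{H_v(z)}^{\,-1}.
\end{equation}
Every element of the coset $\Pi(\C)\Fr_v$ can be written uniquely as
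\begin{equation}\label{coord}
\exp\Bigl(\sum_m(p_m+\sigma_{v,m})\Bigr)\iota,\qquad p_m\in\g_m\otimes\C .
\end{equation}
The $p_m$ are polynomial coordinates on the coset. For $\rho_z(\Fr_v)$ they are equal to $\gamma_z(\sigma_{v,m})$. The right hand side of (\ref{sv}) makes sense on all of $\Omega$, and we define $p_{v,m}$ as its coordinates. This gives a).

Iterated integrals are linearly independent ([Ch]). So the image of $H_v$ on the ball, real or complex, is Zariski dense in $\Pi$.

If $v$ is complex, then $H_v$ is holomorphic, so the pairs $(H_v,\overline{H_v})$ are Zariski dense in $\Pi\times\Pi$. Hence (\ref{sv}) is dense in the whole coset.

If $v$ is real, then $H_v=\overline{H_v}$. So (\ref{sv}) is dense in the $\Pi$-conjugacy class of the involution $\rho_{z_*}(\Fr_v)$. This class contains all involutions of the coset, since two involutions $\varphi,\varphi'$ are conjugated by $(\varphi\varphi')^{1/2}\in\Pi$. The element (\ref{coord}) is an involution if and only if $p_m=0$ for even $m$.

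In both cases the coordinates of the $p_{v,m}$, for the pairs $(v,m)$ which we kept and $m\ge1$, are algebraically independent. Different places involve independent variables. Further, $p_{v,1}$ equals $2\sum\log|\ell_\alpha|_v\,t_\alpha$ up to an additive constant. So it gives the $\log|\ell_\alpha|_v$ up to a common summand. Rescaling $z$ at the place $v$ changes this summand and does not change any $p_{v,m}$. The proposition is proved.

\medskip
{\bf 3. Proof of Theorem \ref{T3}}. A cocycle $c$ defines the graded linear map
$$
I_c:\OO(\Pi)_{\le n}\longrightarrow\cA_{\le n}(F),\qquad f\longmapsto f\circ c .
$$
Let $\Theta$ be a $\Q$-linear functional on the space of such maps which kills $I_{c_z}$ for all $z\in M_{0,r+2}(F)$. We have to show that $\Theta(I_c)=0$ if $\kappa(c)$ is admissible.

Consider the words of weight $m$ formed by the letters $\sigma_{v,i}$, $i\ge2$, and a blank letter of weight one. A word with $j$ blanks defines a map $\cA_m(F)\otimes\C\to V^{\otimes j}\otimes\C$: take the corresponding component of the iterated coproduct and apply the functionals $\sigma_{v,i}$. By the generation statement in s.~4.2, the direct sum of these maps is injective. So every linear functional on $\cA_m(F)$ is a finite sum of their compositions with multilinear forms on $V$.

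Now apply (\ref{word}). The restriction of $\gamma$ to $\uu_1$ is $\kappa(c)-[\ell(o)]$, and the derivations $\partial_u$ do not depend on $c$. It follows that there are polynomials $P_\beta$ on $V^E$, pulled back from $V^E/V$, such that for all cocycles
\begin{equation}\label{theta}
\Theta(I_c)=\sum_\beta h_\beta(c)\,P_\beta(\kappa(c)).
\end{equation}
Here the $h_\beta(c)$ are finitely many distinct monomials in the coordinates of the vectors $\gamma(\sigma_{v,m})$, $2\le m\le n$.

Put $c=c_z$. By Proposition \ref{hodge} we are in the situation of Theorem \ref{ident}. So all $P_\beta$ vanish on the admissible vectors, and (\ref{theta}) gives $\Theta(I_c)=0$. The theorem is proved.

\section{Applications to mixed Tate motives over $\OO_\Sigma$}

In this chapter $r=|\Sigma|$, and $\Sigma$ contains a finite place. So $\varrho\le r-1$, and $\OO_\Sigma^*$ has rank $r-1$.

\medskip
{\bf 1. A family of admissible cocycles}. For $u\in\uu_1$ and $\kappa\in V^E$ put $\langle u,\kappa\rangle=\sum u(\kappa_\alpha)t_\alpha\in\g_1$.

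\begin{lemma}\label{inner}
If $u\in\uu_1$ then $\partial_u=\ad\langle u,[\ell(o)]\rangle$.
\end{lemma}

{\bf Proof}. The fundamental group of $M_{0,4}$ at the tangential base point is defined over $\Z$ ([DG]). So $\uu_1$ acts on it trivially, which settles the case $r=2$. The group at a rational point $z$ is its twist by $c_z$. So the formula holds for $M_{0,4}$ with any rational base point.

In general, use the maps $M_{0,r+2}\to M_{0,4}$ which retain $z_i,z_j,z_l$ and $\infty$. Together they are injective on $\g_2$, which has the basis $[t_{ij},t_{jl}]$, $i<j<l$. So the two derivations agree on the generators of $\g$. The lemma is proved.

\medskip
Choose a basis $\varepsilon_1,\dots,\varepsilon_{r-1}$ of $\OO_\Sigma^*\otimes\Q$ which consists of units and of one generator of a power of $\p$ for each finite $\p\in\Sigma$. Choose a finite set $\Sigma'\supset\Sigma$ such that the components of $[\ell(o)]$ lie in $\OO_{\Sigma'}^*\otimes\Q$, and extend the $\varepsilon_i$ to a basis of this space. Let $e_{1,1},\dots,e_{1,r-1},e'_1,e'_2,\dots$ be the dual basis.

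By Lemma \ref{inner}, $\uu$ acts on $\g$ through the motivic Lie algebra of $\OO_{\Sigma'}$. The latter is free on the $e_{1,i}$, the $e'_j$, and elements
$$
e_{m,i},\qquad m\ge2,\qquad1\le i\le\dim K_{2m-1}(F)\otimes\Q\le r-1
$$
([G], s.~1.5 and 3.6). Its quotient by the ideal generated by the $e'_j$ is the motivic Lie algebra $\uu_\Sigma$ of $\OO_\Sigma$.

The elements $y_i=t_{0i}$, $1\le i\le r-1$, and $x=t_{0r}$ generate a free Lie subalgebra of $\g$. It is the Lie algebra of the fiber of the map which forgets $z_0$. By Lazard's elimination theorem the elements
$$
\delta(e_{m,i}):=(\ad x)^{m-1}y_i
$$
freely generate a subalgebra of the enveloping algebra. (Compare with [D].) Put $\delta(e'_j)=0$.

A cocycle on a free Lie algebra can be prescribed arbitrarily on the generators. For $\tau\in\Q$ define a cocycle $c^\tau$ by
$$
\gamma^\tau(e)=\begin{cases}\tau\delta(e)-\langle e,[\ell(o)]\rangle&\mbox{for the generators $e$ of weight one},\\ \tau\delta(e)&\mbox{for the other generators}.\end{cases}
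$$
Its Kummer class has the components $\tau\varepsilon_i$ at the pairs $(0,i)$, $1\le i\le r-1$, and zero elsewhere. At each prime at most one component has a nonzero valuation. Take a tree in which the two corresponding leaves have the same parent. We see that {\it $\kappa(c^\tau)$ is admissible}.

\begin{proposition}\label{span}
Put $b^\tau(g)=c^\tau(g)c^0(g)^{-1}$. The elements $f\circ b^\tau$, where $f\in\OO(\Pi)$ and $\tau\in\Q$, span $\cA_\bullet(\OO_\Sigma)$.
\end{proposition}

{\bf Proof}. The map $b^\tau$ is a cocycle for the twisted action $\partial^0_u=\partial_u+\ad\gamma^0(u)$, with differential $\gamma^\tau-\gamma^0$. So for generators $u_1,\dots,u_j$ formula (\ref{word}) gives
\begin{equation}\label{tau}
\langle u_1\cdots u_j,\ f\circ b^\tau\rangle=\bigl\langle f,\ (\partial^0_{u_1}+\tau\delta(u_1))\cdots(\partial^0_{u_j}+\tau\delta(u_j))\cdot1\bigr\rangle .
\end{equation}
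By Lemma \ref{inner}, $\partial^0$ vanishes in weight one. So (\ref{tau}) is zero if the word contains one of the letters $e'$. This means that $f\circ b^\tau\in\cA_\bullet(\OO_\Sigma)$.

Let $u\ne0$ be a linear combination of words in the $e_{m,i}$. Let $u'$ be its part of maximal length $j$. The coefficient of $\tau^j$ in $\langle u,f\circ b^\tau\rangle$ is $\langle f,\delta(u')\rangle$, where $\delta$ is extended multiplicatively. Since $\delta(u')\ne0$, the functional $u$ does not kill all the $f\circ b^\tau$. The proposition is proved.

\medskip
{\bf 2. The theorems from the introduction}.

{\bf Proof of Theorem \ref{T1}a)}. The function $f\circ b^\tau$ is a sum of products $(f'\circ c^\tau)(f''\circ c^0)$. So by Proposition \ref{span} and Theorem \ref{T3}, every element of $\cA_\bullet(\OO_\Sigma)$ is a polynomial in motivic iterated integrals on $M_{0,r+2}$ from $o$ to rational points $z$.

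Let $r\ge3$. Lift $o$ and $z$ to disjoint configurations in $F$, and go from the first to the second by moving one point at a time. Each step is a path between rational points of an affine line with $r$ rational punctures. The canonical paths are compatible with composition and with morphisms. So our integrals are polynomials in hyperlogarithms with at most $r$ poles.

If $r=2$, they are already hyperlogarithms with the poles $0,1$. To avoid the tangential end point one can take a rational point for $o$; no step of the argument changes. The part a) is proved.

\medskip
{\bf Proof of Theorem \ref{T2}}. Here $r=2$ and $[\ell(o)]=0$. So $c^0=1$ and $b^\tau=c^\tau$. Consider the functions $f$ dual to the words in $x,y_1$ which end with $y_1$. For them $f\circ c_z=\pm{\rm Li}^{\cal M}_{n_1,\dots,n_m}(z)$.

The product of the elements $(\ad x)^{m_i}y_1$ is the word $x^{m_1}y_1\cdots x^{m_j}y_1$ plus words obtained from it by moving some letters $x$ to the right. By this triangularity our functions $f$ separate the elements $\delta(u')$. So they are sufficient in Proposition \ref{span}. It remains to apply Theorem \ref{T3}. The theorem is proved.

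\medskip
{\bf Proof of Theorem \ref{T1}b)}. Put $s=r-1$. The free Lie algebra $\uu_\Sigma$ has $s$ generators of weight one and at least one of weight three. So the Hilbert series of its enveloping algebra dominates $1/(1-st-t^3)$, and its radius of convergence is less than $1/s$. By the Poincar\'e--Birkhoff--Witt theorem the numbers $s^{-m}\dim(\uu_\Sigma)_m$ are unbounded.

Choose $m$ for which there are linearly independent elements $u_0,\dots,u_M\in(\uu_\Sigma)_m$ with $M>2s^{m+2}$. Independent elements of the same weight in a free associative algebra generate a free subalgebra. Therefore
$$
u=\sum_{\pi\in S_M}{\rm sgn}(\pi)\,\ad u_{\pi(1)}\cdots\ad u_{\pi(M)}(u_0)\ \ne\ 0 .
$$
Lift the $u_i$ to $\uu_m$, and define $\widetilde u\in\uu$ by the same formula. It acts nontrivially on some object of ${\cal M}_T(\OO_\Sigma)$.

On the other hand, take a torsor of paths on a line with $s$ punctures in ${\mathbb A}^1$. Its fiber is the completed free associative algebra on $s$ letters. An element of $\uu_m$ acts on it by the sum of a derivation and a multiplication, both of weight $m$. Such operators form a space of dimension at most $s^{m+2}+s^m<M$. Since $\widetilde u$ is alternating in $M$ elements of $\uu_m$, it acts by zero. So it acts by zero on the Tannakian category generated by all these torsors. The theorem is proved.

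\medskip
{\bf 3. A question}. For $r\ge3$ our proof moves the poles as well as the end points. It is natural to expect that the poles can be fixed arbitrarily, as they are for $r=2$. This would require a version of Theorem \ref{count} for $r+1$ linear forms in two variables. Such systems are not controlled by the Fourier transform, and we do not prove it here.

\bigskip\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[Be]}] Beilinson A.A.: {\it Higher regulators and values of $L$-functions}. J. Soviet Math. 30 (1985), 2036--2070.
\item[{[BD]}] Beilinson A.A., Deligne P.: {\it Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}. Proc. Sympos. Pure Math. 55, Part 2 (1994), 97--121.
\item[{[BeD]}] Betts L.A., Dogra N.: {\it The local theory of unipotent Kummer maps and refined Selmer schemes}. arXiv:1909.05734.
\item[{[BKL]}] Betts L.A., Kumpitsch T., L\"udtke M.: {\it Chabauty--Kim, finite descent, and the Section Conjecture for locally geometric sections}. arXiv:2305.09462.
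\item[{[Bo]}] Borel A.: {\it Cohomologie de ${\rm SL}_n$ et valeurs de fonctions z\^eta aux points entiers}. Ann. Scuola Norm. Sup. Pisa 4 (1977), 613--636.
\item[{[B1]}] Brown F.: {\it Mixed Tate motives over $\Z$}. Ann. of Math. 175 (2012), 949--976.
\item[{[B2]}] Brown F.: {\it Single-valued motivic periods and multiple zeta values}. Forum Math. Sigma 2 (2014), e25.
\item[{[Ch]}] Chen K.-T.: {\it Iterated path integrals}. Bull. Amer. Math. Soc. 83 (1977), 831--879.
\item[{[DW]}] Dan-Cohen I., Wewers S.: {\it Mixed Tate motives and the unit equation}. arXiv:1311.7008.
\item[{[D]}] Deligne P.: {\it Le groupe fondamental unipotent motivique de ${\mathbb G}_m-\mu_N$, pour $N=2,3,4,6$ ou $8$}. Publ. Math. IH\'ES 112 (2010), 101--141.
\item[{[DG]}] Deligne P., Goncharov A.B.: {\it Groupes fondamentaux motiviques de Tate mixte}. Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 1--56.
\item[{[G]}] Goncharov A.B.: {\it Multiple polylogarithms and mixed Tate motives}. arXiv:math/0103059.
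\item[{[Ha]}] Harper A.J.: {\it Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers}. Compositio Math. 152 (2016), 1121--1158.
\item[{[HB]}] Heath-Brown D.R.: {\it The ternary Goldbach problem}. Rev. Mat. Iberoamericana 1 (1985), 45--59.
\item[{[Hi]}] Hirose M.: {\it Mixed Tate motives and cyclotomic multiple zeta values of level $2^n$ or $3^n$}. arXiv:2408.15975.
\item[{[Ho]}] Hoeffding W.: {\it A class of statistics with asymptotically normal distribution}. Ann. Math. Statist. 19 (1948), 293--325.
\item[{[IK]}] Iwaniec H., Kowalski E.: {\it Analytic number theory}. AMS Colloquium Publications 53, 2004.
\item[{[K]}] Kai W.: {\it Notes on Mitsui's Prime Number Theorem with Siegel zeros}. arXiv:2209.11816.
\item[{[KRS]}] Kupers A., Rudenko D., Sierra I.: {\it Mixed Tate motives over number fields}. arXiv:2608.26392.
\item[{[LS]}] Lagarias J.C., Soundararajan K.: {\it Counting smooth solutions to the equation $A+B=C$}. Proc. London Math. Soc. 104 (2012), 770--798.
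\item[{[Lu]}] L\"udtke M.: {\it The motivic Selmer scheme of the thrice-punctured line}. arXiv:2608.11509.
\item[{[M]}] Mitsui T.: {\it Generalized prime number theorem}. Japan. J. Math. 26 (1956), 1--42.
\end{itemize}

\end{document}
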